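\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Le}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[equation]{Example}
\newtheorem{question}[equation]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\hV}{\widehat V}

\begin{document}

\title{\bf Uniformly homotopy equivalent domains in Hilbert space are quasiconformally equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\small {\bf Abstract.}
We prove that a homotopy equivalence between domains in separable infinite dimensional Hilbert space, if it is uniform for the quasihyperbolic metrics, can be deformed to a homeomorphism that is bilipschitz for these metrics. This classifies uniform domains up to quasim\"obius maps, and it gives a boundary extension theorem and a Riemann mapping theorem.}

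\vspace{3mm}
\noindent
{\small {\bf Mathematics Subject Classification (2020).} 30C65, 30L10, 46B80, 57N20.}

\section{Introduction}\label{s1}

This paper is concerned with the existence of quasim\"obius maps between domains. Such maps preserve uniform domains, by theorems of V\"ais\"al\"a \cite{V2,V} in Banach spaces and of Xie \cite{X} in proper metric spaces (under a local quasiconvexity condition). We ask what else they preserve, and we give a complete answer in Hilbert space.

Throughout, $H$ is a separable infinite dimensional real Hilbert space. A \emph{domain} is a nonempty open connected set $\Omega\subsetneq H$. We write $d(x)=\dist(x,\p\Omega)$, and $k$ denotes the \emph{quasihyperbolic metric}, the length metric with element $|dx|/d(x)$. Two maps $\Omega_1\to\Omega_2$ are \emph{uniformly homotopic} if they are joined by a uniformly continuous homotopy $(\Omega_1,k)\times[0,1]\to(\Omega_2,k)$. A uniformly continuous map $f:(\Omega_1,k)\to(\Omega_2,k)$ is a \emph{uniform homotopy equivalence} if there is a uniformly continuous $g:(\Omega_2,k)\to(\Omega_1,k)$ such that $gf$ and $fg$ are uniformly homotopic to the identity maps. Here is our main theorem.

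\begin{Th}\label{main}
Every uniform homotopy equivalence $f:\Omega_1\to\Omega_2$ between domains in $H$ is uniformly homotopic to an $L$-bilipschitz homeomorphism $(\Omega_1,k)\to(\Omega_2,k)$. The constant $L$ depends only on a common modulus of continuity of $f$, $g$ and the two homotopies.
\end{Th}

Homeomorphisms that are bilipschitz for $k$ are freely quasiconformal in the sense of \cite{V}. Nothing is assumed about the boundaries or the topology of the domains, and $f$ need not be injective or surjective. For uniform domains we obtain the following classification.

\begin{Th}\label{class}
Let $\Omega_1\subset H$ be a uniform domain. A domain $\Omega_2\subset H$ is quasim\"obius equivalent to $\Omega_1$ if and only if it is uniform and uniformly homotopy equivalent to $\Omega_1$.
\end{Th}

In the contractible case the uniform homotopy type can be read off from the boundary. We call a domain \emph{Lipschitz uniform} if there are $c\ge1$ and $p:\Omega\times[0,\infty)\to\Omega$ with
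\begin{equation}\label{lu}
p(x,0)=x,\quad d(p(x,t))\ge t/c,\quad |p(x,t)-p(y,s)|\le c(|x-y|+|t-s|).
\end{equation}
In other words, each point is joined to $\infty$ by a carrot that depends on the point in a Lipschitz way. Such a domain is unbounded and uniform. Unboundedness is a normalization, since any domain can be inverted at a boundary point.

\begin{Th}\label{ext}
Let $\Omega_1,\Omega_2\subset H$ be Lipschitz uniform domains. Every power quasisymmetric homeomorphism $\p\Omega_1\to\p\Omega_2$ extends to a quasisymmetric homeomorphism $\overline\Omega_1\to\overline\Omega_2$ whose restriction $(\Omega_1,k)\to(\Omega_2,k)$ is bilipschitz. A bilipschitz boundary map has an extension that is also bilipschitz in the norm.
\end{Th}

Every nonempty closed subset of $H$ is isometric to the boundary of a Lipschitz uniform domain (Example \ref{model}). Thus the quasisymmetry classes of these domains correspond bijectively to the power quasisymmetry classes of nonempty closed subsets of $H$. The class of the ball is described by the following Riemann mapping theorem.

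\begin{Th}\label{riem}
A domain $\Omega\subset H$ is quasisymmetrically equivalent to a half space if and only if it is Lipschitz uniform and $\p\Omega$ is quasisymmetrically equivalent to $H$. A domain is quasim\"obius equivalent to the unit ball if and only if its image under an inversion centered at a boundary point satisfies these two conditions.
\end{Th}

The problem of deciding which domains in space are quasiconformally equivalent goes back to Gehring and V\"ais\"al\"a \cite{GV}. V\"ais\"al\"a \cite{V2,V} developed the dimension free theory. Later work such as \cite{HLVW,ZP} studies the properties of a given homeomorphism between domains, and we know of no earlier general existence theorem in that theory. Theorem \ref{main} is a metric counterpart of the classification of Hilbert manifolds by homotopy type, due to Burghelea--Kuiper, Eells--Elworthy and Henderson \cite{BK,EE,He}. That classification gives no metric control. For instance, it does not distinguish a ball from $H\setminus\{0\}$. Theorem \ref{ext} is modeled on the extension theorem of Tukia and V\"ais\"al\"a \cite{TV} for Euclidean half spaces, and its coarse part is the extension theorem of Bonk and Schramm \cite{BoS}. Condition \eqref{lu} is in the spirit of the strongly uniform domains of Heinonen and Yang \cite{HY}.

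Theorem \ref{main} is proved in two steps. Let $S$ be the unit sphere of $H$. In Section \ref{s3} we show that $(\Omega,k)\times S$ is bilipschitz equivalent to $(\Omega,k)$. In Section \ref{s4} we show that a uniform homotopy equivalence gives a bilipschitz homeomorphism $\Omega_1\times S\to\Omega_2\times S$. The second step uses Klee's graph trick \cite{Kl} and Mazur's infinite repetition \cite{M1,M2}. The usual repetition takes place in an unbounded fiber, which a bounded quasihyperbolic ball could not absorb. We carry it out in infinitely many separated balls of the bounded fiber $S$.

\section{Preliminaries}\label{s2}

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on the data of the statement being proved, and $A\approx B$ if $A\lesssim B\lesssim A$. Products carry the sum metric. Unless the norm is indicated, a domain carries the metric $k$. We fix the function $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/4]$, equals $0$ on $[1/2,\infty)$, and is linear in between.

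The space $(\Omega,k)$ is a complete length space, and (see \cite[Section 3]{V})
\begin{equation}\label{qh}
\begin{gathered}
\log\Big(1+\frac{|x-y|}{d(x)}\Big)\le k(x,y),\qquad \Big|\log\frac{d(x)}{d(y)}\Big|\le k(x,y),\\
k(x,y)\le \frac{2|x-y|}{d(x)}\quad\text{if } |x-y|\le d(x)/2 .
\end{gathered}
\end{equation}
Hence uniformly continuous maps at distance at most $1/4$ are uniformly homotopic along line segments. Uniformly homotopic maps are at bounded distance. For $y,z\in\Omega$ we put
$$[y;z]=\frac{y-z}{d(z)}\in H .$$

A domain is \emph{uniform} if, for some $c$, any two points $x,y$ are joined in it by a path of length at most $c|x-y|$, each point $z$ of which cuts off a subpath of length at most $c\,d(z)$. A homeomorphism $f$ is \emph{$\eta$-quasisymmetric} if $|fx-fy|/|fx-fz|\le\eta(|x-y|/|x-z|)$ for distinct $x,y,z$, where $\eta$ is a homeomorphism of $[0,\infty)$. It is \emph{power quasisymmetric} if one can take $\eta(t)=C\max(t^\alpha,t^{1/\alpha})$ with $0<\alpha\le1$. It is \emph{quasim\"obius} if the analogous inequality holds for cross ratios. These notions always refer to the norm. We use the following results of V\"ais\"al\"a \cite{V1,V2,V}.

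\begin{Th}\label{vai}
Let $F:\Omega_1\to\Omega_2$ be a homeomorphism between domains.
\begin{enumerate}
\item[(1)] If $F$ is quasim\"obius, then $F$ and $F^{-1}$ are uniformly continuous for $k$, and $\Omega_2$ is uniform whenever $\Omega_1$ is.
\item[(2)] If both domains are uniform and $F$ is bilipschitz for $k$, then $F$ is quasim\"obius.
\item[(3)] If $F$ is quasim\"obius, it extends to a homeomorphism of the closures in $H\cup\{\infty\}$. If the extension fixes $\infty$, then $F$ is quasisymmetric.
\end{enumerate}
Moreover, a quasisymmetric map of a connected space is power quasisymmetric, and an $\eta$-quasisymmetric homeomorphism between subsets of $H$ extends to an $\eta$-quasisymmetric homeomorphism of their closures.
\end{Th}

By an \emph{embedding} we always mean an injective open map, defined on an open set, that is locally $L$-bilipschitz for a single constant $L$. A locally $L$-Lipschitz map on a length space is $L$-Lipschitz. So a bijective embedding between length spaces is bilipschitz.

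\begin{Le}\label{closed}
Let $X$ be a complete length space, $Y$ a length space, and $e:U\to Y$ an embedding of an open set $U\subset X$. If $K\subset U$ is closed in $X$ and $r=\dist(K,X\setminus U)>0$, then $e(K)$ is closed.
\end{Le}

\begin{proof}
Let $x\in K$, and let $\gamma$ be a path from $e(x)$ of length $\ell<r/L$. Any initial part of $\gamma$ lying in $e(U)$ lifts to a path of length at most $L\ell<r$. By completeness the lift has an endpoint, which lies in $U$. Since $e(U)$ is open, all of $\gamma$ lifts. Thus $e^{-1}$ takes Cauchy sequences in $e(K)$ to Cauchy sequences in $K$.
\end{proof}

\begin{Le}\label{chart}
Let $Z$ be a metric space. Suppose $\varphi:Z\to\Omega$ and $\log\lambda:Z\to\R$ are locally $L$-Lipschitz and $\lambda\approx d\circ\varphi$. For each $R$, the map
$$(z,y)\mapsto \big(z,(y-\varphi(z))/\lambda(z)\big)$$
is an embedding of $\{(z,y)\in Z\times\Omega:k(y,\varphi(z))<R\}$ into $Z\times H$ with bounded second component.
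\end{Le}

\begin{proof}
The inverse is $(z,b)\mapsto(z,\varphi(z)+\lambda(z)b)$. It is continuous, so the image is open. By \eqref{qh} we have $d(y)\approx\lambda(z)$ and $|b|\lesssim1$, and near $z$ both $\varphi$ and $\lambda$ are $C\lambda(z)$-Lipschitz in norm. This gives both local Lipschitz bounds.
\end{proof}

An \emph{isotopy} of $X$ is a family of bijections $h^\tau$, $0\le\tau\le1$, with $h^0=\id$, such that $h^\tau(x)$ and $(h^\tau)^{-1}(x)$ are Lipschitz in $(\tau,x)$. Isotopies can be composed and inverted. An isotopy of $\Omega\times V$, with $V$ a Hilbert space, has \emph{bounded support} if it is the identity outside $\Omega\times B$ for some ball $B$. We use two constructions.

\begin{enumerate}
\item[(I1)] If $a:Z\times V\to V$ is bounded, Lipschitz, and $\frac12$-Lipschitz in the second variable, then $(z,v)\mapsto(z,v+\tau a(z,v))$ is an isotopy. This follows from the contraction principle.
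\item[(I2)] In the situation of Lemma \ref{closed}, if $h^\tau$ is an isotopy of $X$ equal to the identity outside $K$, then $eh^\tau e^{-1}$, extended by the identity, is an isotopy of $Y$. Indeed, the local Lipschitz bounds hold on each of the open sets $e(U)$ and $Y\setminus e(K)$.
\end{enumerate}

The next lemma replaces partitions of unity, whose multiplicity cannot be bounded in $H$. It is a local variant of the convex analytic approach to Kirszbraun's theorem; compare \cite{AGM}.

\begin{Le}\label{smooth}
Let $A$ be a subset of a Hilbert space, let $\varphi$ map $A$ into a Hilbert space, and let $\rho,\sigma:A\to(0,\infty)$. Suppose that for $x,a\in A$ with $|a-x|\le\rho(x)$,
$$\frac{\rho(a)}{\rho(x)},\ \frac{\sigma(a)}{\sigma(x)}\in[1/K,K],\qquad |\varphi(a)-\varphi(x)|\le\sigma(x).$$
Then there are $C=C(K)$ and a map $\psi$ on $A$ such that $|\psi-\varphi|\le C\sigma$ and
$$|\psi(x)-\psi(x')|\le C\,\frac{\sigma(x)}{\rho(x)}\,|x-x'|\qquad\text{if } |x-x'|\le\frac{\rho(x)}{4K}.$$
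\end{Le}

\begin{proof}
Put $w=\rho/\sigma$ and $T_x=A\cap\overline B(x,\rho(x))$. For $x\in T\subset T_x$ let
$$J_{x,T}(q,y)=\sup_{a\in T}\big\{w(a)^2|y-\varphi(a)|^2-\lambda|q-a|^2\big\}+2\lambda|q-x|^2,$$
where $\lambda=\lambda(K)$ is a large constant. Fix $x$ and rescale so that $\rho(x)=\sigma(x)=1$. Then $K^{-2}\le w\le K^2$ on $T_x$, and $J_{x,T}-\lambda|q|^2-K^{-4}|y|^2$ is convex and continuous. So $J_{x,T}$ has a unique minimizer. Let $\psi(x)$ be its $y$-component when $T=T_x$.

We have $J_{x,T}(x,\varphi(x))\le K^4$. Taking $a=x$ gives $J_{x,T}(q,y)\ge|y-\varphi(x)|^2+\lambda|q-x|^2$. Hence the minimizer lies in the open set
$$\{|y-\varphi(x)|<2K^2,\ |q-x|<2K^2/\sqrt\lambda\}.$$
This proves the first estimate. On that set the term of the supremum with $a=x$ exceeds $-4K^4$. If $\lambda$ is large enough, all terms with $|a-x|\ge r:=1/(4K^2)$ are less than $-4K^4$. By convexity, the minimizer is therefore the same for all $T$ with $A\cap B(x,r\rho(x))\subset T\subset T_x$.

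Let $|x-x'|\le1/(4K)$. The set $T=A\cap\overline B(x,1/(2K))$ satisfies this condition both for $x$ and for $x'$. Up to a constant, $J_{x',T}-J_{x,T}=4\lambda\langle q,x-x'\rangle$. So strong convexity gives, for the two minimizers,
$$\lambda|q-q'|^2+K^{-4}|y-y'|^2\le2\lambda|q-q'||x-x'|.$$
It follows that $|y-y'|\le K^2\sqrt\lambda\,|x-x'|$.
\end{proof}

\begin{Cor}\label{approx}
A uniformly continuous map $f:(\Omega_1,k)\to(\Omega_2,k)$ is a uniform limit of Lipschitz maps. Their constants depend only on the error and on the modulus of continuity of $f$.
\end{Cor}

\begin{proof}
Given a small $\eps$, apply Lemma \ref{smooth} with $K=2$, $\sigma=\eps\,d\circ f$ and $\rho=\delta d$, where $\delta$ is small enough. Then use \eqref{qh}.
\end{proof}

\section{Absorbing a sphere}\label{s3}

This Section is devoted to the following statement. All constants in it are absolute.

\begin{Prop}\label{absorb}
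For every domain $\Omega$ there is a $C$-bilipschitz homeomorphism $\Xi:\Omega\times S\to\Omega$ with $k(\Xi(x,\theta),x)\le1/4$.
\end{Prop}

Statements of this kind are related to the questions on balls, spheres and half spaces discussed in \cite{BL,I}. We need the controlled form above and prove it in full. The idea of shifting a factor along an infinite product comes from infinite dimensional topology; see \cite{To}, and \cite{Ho} for a Lipschitz instance.

We first choose, in a Lipschitz way, a direction in which a given vector is small.

\begin{Le}\label{vacant}
There is a Lipschitz map $\nu$ from $\ell_2$ to its unit sphere such that $\sum_{n\ge1}|\nu_n(b)||b_n|\le1/4$ for all $b=(b_n)_{n\ge1}$.
\end{Le}

\begin{proof}
Let $\eps=1/8$, $b_0=\eps$ and $t_n=(\sum_{m\ge n}b_m^2)^{1/2}$. For $n\ge1$ put
$$m_n=\min(|b_{n-1}|,\eps),\qquad \mu_n=m_n\,\chi(t_n/4\eps).$$
Let $n_0\ge0$ be the last index with $t_{n_0}\ge\eps$. Then $|\mu|^2\ge\sum_{n>n_0}m_n^2\ge\eps^2$. Let $n_1\ge1$ be the first index with $t_{n_1}<2\eps$. Then $\mu_n=0$ for $n<n_1$, and $\sum_{n\ge n_1}m_n^2\le(3\eps)^2$. If $b'$ is another vector, say with $n_1(b')\ge n_1(b)$, these facts give
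$$|\mu-\mu'|\le|b-b'|+3\eps\cdot|b-b'|/\eps .$$
So $\nu=\mu/|\mu|$ is Lipschitz, and $\sum\nu_n|b_n|\le t_{n_1}<1/4$.
\end{proof}

Let $\mathcal O$ be the set of orthogonal operators $T$ on $H$ with $T-I$ Hilbert--Schmidt, equipped with the Hilbert--Schmidt distance. The next lemma is a Lipschitz version of Kuiper's argument \cite{Ku}.

\begin{Le}\label{kuiper}
There is a map $A:[0,1]\times\mathcal O\to GL(H)$, Lipschitz for the operator norm, with $A(0,T)=I$, $A(1,T)=T$ and $\|A^{\pm1}\|\le C$.
\end{Le}

\begin{proof}
Fix linear isometries $W_0,W_1,\dots:H\to H$ with mutually orthogonal ranges. Put $K=T-I$ and $b_n=\|KW_n\|_{HS}$ for $n\ge1$. Then $b\in\ell_2$ is a Lipschitz function of $T$. So is the isometry $W=\sum_{n\ge1}\nu_n(b)W_n$, and $\|KW\|\le1/4$.

We deform $T$ to $I$ in four stages. First move linearly to $T_1=T-KWW^*$, which satisfies $T_1W=W$. Next conjugate by $\exp(\theta(W_0W^*-WW_0^*))$, $0\le\theta\le\pi/2$. We reach an operator $T_2$ that fixes $H''=W_0H$ pointwise. With respect to $H=H'\oplus H''$,
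$$T_2=\begin{pmatrix}a&0\\ c&I\end{pmatrix},$$
where $a^{-1}$ is the corresponding corner of $T_2^{-1}$. Third, move $c$ linearly to $0$.

Finally identify $H''$ with an infinite orthogonal sum of copies of $H'$, so that the operator is $\diag(a,I,I,\dots)$. If $R_\theta$ is the rotation of $H'\oplus H'$ by the angle $\theta$, then
$$\diag(a,I)\,R_\theta\,\diag(a^{-1},I)\,R_{-\theta},\qquad 0\le\theta\le\pi/2,$$
joins $I$ to $\diag(a,a^{-1})$. Use this path, with $a^{-1}$ in place of $a$, on the blocks $(2,3),(4,5),\dots$ to reach $\diag(a,a^{-1},a,\dots)$. Then use it backwards on the blocks $(1,2),(3,4),\dots$ to reach $I$. At every stage the operators and their inverses are uniformly bounded, and they are Lipschitz in $T$ and in the parameter.
\end{proof}

We now use the parallel transport map, familiar from the work of Terng and Thorbergsson \cite{TT}. Let $\mathfrak g$ be the Hilbert space of skew-adjoint Hilbert--Schmidt operators on $H$, and let $Z=L^2([0,1];\mathfrak g)$. For $u\in Z$ let $P_u:[0,1]\to\mathcal O$ solve $P_u'=uP_u$, $P_u(0)=I$. Put $P(u)=P_u(1)$. Since $(P_v^{-1}P_u)'=P_v^{-1}(u-v)P_u$, we have
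\begin{equation}\label{transport}
\|P_u(t)-P_v(t)\|_{HS}\le|u-v| .
\end{equation}
Define
$$u*v=u+P_uvP_u^{-1},\qquad \bar v=-P_v^{-1}vP_v .$$
Then $P_{u*v}=P_uP_v$ and $P_{\bar v}=P_v^{-1}$. So $u\mapsto u*v$ is a bijection of $Z$ with inverse $u\mapsto u*\bar v$. Also $|u*v-u|=|v|$. By \eqref{transport}, both $u*v$ and $u*\bar v$ are Lipschitz in $(u,v)$ when $u$ ranges over all of $Z$ and $v$ over a bounded set.

Fix an orthonormal basis $e_0,e_1,\dots$ of $H$.

\begin{Le}\label{write}
There is an isotopy $\Phi_\tau$ of $S\times Z$ that moves the $Z$-coordinate by at most $C$, such that if $(\theta',u')=\Phi_1(\theta,u)$, then
$$\theta'=P(u)^{-1}\theta\qquad\text{and}\qquad\theta=P(u')e_0 .$$
Moreover, $S$ is Lipschitz contractible.
\end{Le}

\begin{proof}
For unit vectors $x,y$ with $\langle x,y\rangle=\cos\alpha\in[-1/4,1/4]$, where $0<\alpha<\pi$, put
$$X(x,y)=\frac{\alpha}{\sin\alpha}\big(\langle\cdot,x\rangle y-\langle\cdot,y\rangle x\big)\in\mathfrak g .$$
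This is Lipschitz in $(x,y)$, and $\exp(X(x,y))x=y$. For $\omega\in S$ let $b_n=\langle\omega,e_n\rangle$ and $w=\sum_{n\ge1}\nu_n(b)e_n$. Then $w\perp e_0$ and $|\langle w,\omega\rangle|\le1/4$. Let $\zeta(\omega)\in Z$ equal $2X(e_0,w)$ on $[0,1/2]$ and $2X(w,\omega)$ on $(1/2,1]$. The map $\zeta$ is bounded and Lipschitz, and $P(\zeta(\omega))e_0=\omega$. In particular $P_{\zeta(\omega)}(t)e_0$ is a Lipschitz contraction of $S$, whose existence is due to Nowak \cite{N} (see also \cite{BS}).

For $\tau\le1/2$ set $\Phi_\tau(\theta,u)=(A\theta/|A\theta|,u)$ with $A=A(2\tau,P(u)^{-1})$. For $\tau\ge1/2$ set
$$\Phi_\tau(\theta,u)=\big(\omega,\ u*((2\tau-1)\zeta(\omega))\big),\qquad\omega=P(u)^{-1}\theta .$$
This is an isotopy, by Lemma \ref{kuiper} and the properties of $*$. At $\tau=1$ we have $P(u')e_0=P(u)P(\zeta(\omega))e_0=P(u)\omega=\theta$.
\end{proof}

Thus $\Phi_1$ records $\theta$ in the $Z$-coordinate. We repeat this at all small scales.

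\begin{Le}\label{shift}
There are bijections $\Psi_s:S\times H\to H$, $s>0$, such that for $w=\Psi_s(\theta,z)$ and $w'=\Psi_{s'}(\theta',z')$ we have $|w-z|\le Cs$ and
\begin{align*}
|w-w'|&\le C(|s-s'|+s|\theta-\theta'|+|z-z'|),\\
s|\theta-\theta'|+|z-z'|&\le C(|s-s'|+|w-w'|).
\end{align*}
\end{Le}

\begin{proof}
Identify the second factor and the target isometrically with $\bigoplus_{j\in\Z}Z$. Let $s_j=2^{-j}$ and write $s=(1+\tau)s_{m+1}$ with $0\le\tau\le1$. Put $w_j=z_j$ for $j<m$. Put $\theta_m=\theta$ and
$$(\theta_{j+1},w_j/s_j)=\Phi_{\tau_j}(\theta_j,z_j/s_j)\qquad(j\ge m),$$
where $\tau_m=\tau$ and $\tau_j=1$ for $j>m$. Since $\Phi_0=\id$, the two definitions at a dyadic value of $s$ agree. We have $|w_j-z_j|\le Cs_j$, so $|w-z|\le Cs$.

For $j>m$, Lemma \ref{write} gives
\begin{equation}\label{read}
\theta_j=P(w_j/s_j)e_0 .
\end{equation}
Conversely, given $w$, define $\theta_j$ for $j>m$ by \eqref{read}. By Lemma \ref{write}, the first component of $\Phi_1^{-1}(\theta_{j+1},w_j/s_j)$ is $\theta_j$, and its second component determines $z_j$. Then $\Phi_\tau^{-1}(\theta_{m+1},w_m/s_m)$ determines $\theta$ and $z_m$. So $\Psi_s$ is bijective.

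Suppose $s,s'\in[s_{m+1},s_m]$, and let $\Delta_j=s_j|\theta_j-\theta_j'|$. The step $j=m$ gives
$$\Delta_{m+1}+|w_m-w'_m|\lesssim|s-s'|+\Delta_m+|z_m-z_m'|.$$
For $j>m$, Lemma \ref{write} and \eqref{transport} give
$$\Delta_{j+1}\le\tfrac12(\Delta_j+|z_j-z_j'|),\qquad|w_j-w_j'|\lesssim\Delta_j+|z_j-z_j'| .$$
Taking $\ell_2$ norms yields the first inequality. In the other direction, \eqref{read} gives $\Delta_j\le|w_j-w_j'|$ for $j>m$. Hence
$$\Delta_j+|z_j-z_j'|\lesssim|w_j-w_j'|+|w_{j+1}-w'_{j+1}|\qquad(j\ge m),$$
with an additional term $|s-s'|$ when $j=m$. This yields the second inequality. For general $s,s'$, pass through the dyadic values between them, and note that $s|\theta-\theta'|\le4|s-s'|$ if $s'<s/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{absorb}]
Let $C$ be as in Lemma \ref{shift}, let $\eps=1/(8C)$, and put
$$\Xi(x,\theta)=\Psi_{\eps d(x)}(\theta,x).$$
Then $|\Xi(x,\theta)-x|\le d(x)/8$, and $\Xi$ is locally Lipschitz with an absolute constant.

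Given $w\in\Omega$, let $z(s)$ be the $H$-component of $\Psi_s^{-1}(w)$, and put $z(0)=w$. This function is $C$-Lipschitz on $[0,\infty)$. So the equation $s=\eps\dist(z(s),H\setminus\Omega)$ has exactly one solution. It is not $0$, and hence $z(s)\in\Omega$. Thus $\Xi$ is bijective. For two points $w,w'$ the solutions satisfy $|s-s'|\le\frac18(|s-s'|+|w-w'|)$. Lemma \ref{shift} now gives $s|\theta-\theta'|+|z-z'|\lesssim|w-w'|$. Since $s\approx d(z)\approx d(w)$, the inverse of $\Xi$ is locally Lipschitz with an absolute constant.
\end{proof}

\section{Stable equivalence of domains}\label{s4}

In this Section $M,N$ are domains, and $f:M\to N$, $g:N\to M$ are Lipschitz maps with $gf$ and $fg$ uniformly homotopic to the identity maps. Constants depend only on the Lipschitz constants and on the moduli of continuity of the homotopies.

Let $V=H\oplus H\oplus\R$ and $\hV=V\cup\{\infty\}$. We give $\hV$ the spherical length metric, so that it is a copy of $S$. On a bounded subset of $V$ this metric is comparable to the norm. Equivalent Hilbert norms on $V$ give bilipschitz equivalent spherical metrics, and inversions are bilipschitz on $\hV$.

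\begin{Prop}\label{stable}
There is a bilipschitz homeomorphism $\Theta:M\times\hV\to N\times\hV$ such that the $N$-component of $\Theta(x,\infty)$ is $f(x)$.
\end{Prop}

Define maps
\begin{align*}
F(x,b_1,b_2)&=(y,[x;gy],b_2), & y&=fx+d(fx)b_1, & |b_1|&<1/2,\\
G(y,b_1,b_2)&=(x',b_1,[y;fx']), & x'&=gy+d(gy)b_2, & |b_2|&<1/2 .
\end{align*}
In the first line $k(y,fx)\le1$, so $k(x,gy)\lesssim1$, and similarly in the second. By two applications of Lemma \ref{chart}, $F$ is an embedding into $N\times H^2$ and $G$ is an embedding into $M\times H^2$. The new coordinates $[x;gy]$ and $[y;fx']$ are bounded by a constant $R\ge1$.

\begin{Le}\label{unknot}
There are $0<\delta<1/100$ and isotopies with bounded support, $\tilde h^\tau$ of $M\times H^2$ and $h^\tau$ of $N\times H^2$, such that
$$\tilde h^1GF=\id\ \text{ on }M\times\{|b|<\delta\},\qquad h^1FG=\id\ \text{ on }N\times\{|b|<\delta\}.$$
\end{Le}

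\begin{proof}
By symmetry it is enough to treat $GF$. Throughout the proof, $y=fx+d(fx)b_1$.

\smallskip\noindent
{\bf Step 1.} Consider Lipschitz maps $q:M\times\{|b_1|<1/2\}\to M$ with $k(q(x,b_1),gy)\le A$, and put $r=e^{-A}/2$. On $M\times\{|b_1|<1/2,\ |b_2|<r\}$ define
$$e_q(x,b_1,b_2)=(x',[x;gy],[y;fx']),\qquad x'=q(x,b_1)+d(gy)b_2 .$$
By Lemma \ref{chart}, both $(x,b_1,b_2)\mapsto(x,y,x')$ and $(x,y,x')\mapsto(x',[x;gy],[y;fx'])$ are embeddings. So $e_q$ is an embedding, and its $H^2$-component is bounded. For $q=gy$ we have $e_q=GF$.

Suppose $q,q'$ are two such maps and $a=(q'-q)/d(gy)$ satisfies $|a|\le r/10$. By (I1),
$$(x,b_1,b_2)\mapsto\big(x,\ b_1,\ b_2+\tau\chi(2|b_1|)\chi(|b_2|/r)\,a(x,b_1)\big)$$
is an isotopy. It is supported in $\{|b_1|\le1/4,\ |b_2|\le r/2\}$. On the tube $\{|b_1|\le1/8,\ |b_2|\le r/4\}$, its final map followed by $e_q$ equals $e_{q'}$. By (I2), on this tube $e_{q'}$ equals $e_q$ followed by the final map of an isotopy with bounded support.

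Now deform $q=gy$ to $gfx$ through the maps $g(fx+\tau d(fx)b_1)$, and then to $x$ through the given homotopy. These homotopies have bounded tracks, which fixes $A$ and $r$. By Corollary \ref{approx} we can replace them by a finite chain of Lipschitz maps, with the same endpoints, in which consecutive maps satisfy $|a|\le r/10$. It therefore remains to show that, for $q=x$, the map $e_q$ agrees on some tube $M\times\{|b|<\delta\}$ with the final map of an isotopy with bounded support.

\smallskip\noindent
{\bf Step 2.} For $q=x$ we have $x'=x+d(gy)b_2$ and
$$e_q(x,b_1,b_2)=\big(x',\ [x';gy]-b_2,\ [y;fx']\big).$$
We obtain this map from four isotopies. Let $0<\eps<r$ be small.

(a) Put $a_0(x,b)=\chi(2|b_1|)\chi(|b_2|/\eps)\,d(gy)\,b_2$. Since $d(gy)\approx d(x)$, we have $|a_0|\lesssim\eps d(x)$. In norm, the local Lipschitz constants of $a_0$ in $x$, $b_1$, $b_2$ are at most $C\eps$, $C\eps d(x)$, $Cd(x)$ respectively. Extend $a_0$ by $0$ for $x\notin M$; it is then $C\eps$-Lipschitz in $x$ on all of $H$. So $x\mapsto x+\tau a_0(x,b)$ is a bilipschitz homeomorphism of $H$ that preserves $M$ and changes $d$ by a factor at most $2$. Hence $(x,b)\mapsto(x+\tau a_0,b)$ is an isotopy of $M\times H^2$. Write its final map as $(x,b)\mapsto(x',b)$. The inverse $x=x(x',b)$ satisfies $k(x,x')\lesssim\eps$, and it is $C\eps$-Lipschitz in $b_1$.

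(b) With $x=x(x',b)$, put
$$a_1(x',b)=[y;fx']-b_1=[fx;fx']+\Big(\frac{d(fx)}{d(fx')}-1\Big)b_1 .$$
The last expression makes sense for all $b$, and it vanishes if $|b_1|\ge1/4$ or $|b_2|\ge\eps/2$. It is Lipschitz, $|a_1|\lesssim\eps$, and it is $C\eps$-Lipschitz in $b_1$. By (I1), adding $\tau a_1$ to $b_1$ is an isotopy. After (a) and (b), a point with $|b_1|\le1/16$ and $|b_2|\le\eps/4$ has moved to $(x',c,b_2)$, where $x'=x+d(gy)b_2$, $c=[y;fx']$ and $|c|\le1/8$.

(c) The point $y=fx'+d(fx')c$ is a function of $(x',c)$, and $|[x';gy]|\le R$. By (I1), subtracting
$$\tau\chi(2|c|)\chi(|b_2|/8R)\,[x';gy]$$
from $b_2$ is an isotopy. It moves our point to $(x',c,b_2-[x';gy])$.

(d) Rotate each $b\in H\oplus H$ by the angle $\tau\chi(|b|/8R)\pi/2$. This is an isotopy. Its final map is $(c,w)\mapsto(-w,c)$ for $|(c,w)|\le2R$, so it takes our point to $e_q(x,b_1,b_2)$.

All four isotopies have bounded support, and the lemma follows.
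\end{proof}

Put $X=M\times\hV$ and $Y=N\times\hV$. Maps of $\hV$ act on these spaces through the second factor.

\begin{Le}\label{pants}
For a suitable equivalent Hilbert norm on $V$, there are an open ball $B\subset V$, disjoint closed balls $D,D'\subset B$, and embeddings $i$, from a subset of $X$ into $Y$, and $j$, from a subset of $Y$ into $X$, with these properties.
\begin{enumerate}
\item[(1)] $i$ is defined on an $\eps$-neighborhood of $M\times(\hV\setminus D)$, for some $\eps>0$.
\item[(2)] $j$ is defined on an $\eps$-neighborhood of $Y_0=Y\setminus i(M\times D')$.
\item[(3)] $ji=\id$ on $M\times(\hV\setminus B_0)$, where $B_0\subset B$ is a smaller closed concentric ball containing $D\cup D'$.
\item[(4)] The $N$-component of $i(x,\infty)$ is $f(x)$.
\end{enumerate}
\end{Le}

\begin{proof}
Write $v=(b_1,b_2,t)\in V$, and let $F$ and $G$ act as the identity on $t$. With the isotopies of Lemma \ref{unknot}, put
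$$h(y,b,t)=(h^{\chi(|t|/4)}(y,b),t),\qquad\tilde h(x,b,t)=(\tilde h^{\chi(|t-10|/4)}(x,b),t).$$
These are the identity when $|v|$ is large, so they are bilipschitz homeomorphisms of $Y$ and $X$. Let $\beta(v,r)$ denote open balls for the norm
$$\|v\|^2=10^4|b_1|^2+|b_2|^2/R^2+t^2 .$$
Then $i_0=hF$ is an embedding of $M\times\beta(0,40)$. The map $G$ sends $N\times\{|v|<\delta\}$ into $M\times\beta(0,2)$. So by Lemma \ref{unknot},
\begin{equation}\label{engulf}
i_0(M\times\beta(0,2))\supset N\times\{|v|<\delta\}.
\end{equation}

Let $v_*=(0,0,10)$ and $r=\delta/(2R)$. On $M\times\beta(v_*,r)$ we have $i_0=F$, with values in $N\times Q$, where
$$Q=\{|b_1|\le R,\ |b_2|\le1/4,\ |t-10|\le1\}.$$
The open set $\hV\setminus Q$ is connected. So a finite composition of maps supported in small balls gives a bilipschitz homeomorphism of $\hV$ that fixes $Q$ pointwise and sends $0$ to $\infty$. It maps $\hV\setminus\{|v|\le\delta/2\}$ onto a bounded set. Follow it by a radial compression of the variable $b_2$ that is the identity for $|b_2|\le1/4$. This gives an embedding $\theta$ of $\hV\setminus\{|v|\le\delta/2\}$ onto a bounded subset of $\{|b_2|<1/2\}$, with $\theta=\id$ on $Q$. Put $j_0=\tilde hG\theta$. By Lemma \ref{unknot}, $j_0i_0=\id$ on $M\times\beta(v_*,r)$.

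Let $\kappa$ be the inversion in the sphere $\p\beta(v_*,r)$, and set
$$i=i_0\kappa,\qquad j=\kappa j_0,\qquad D=\kappa(\hV\setminus\beta(0,20)),\qquad D'=\kappa(\overline\beta(0,2)).$$
Take $B=\beta(v_*,2r)$ and $B_0=\overline\beta(v_*,r)$. Property (2) follows from \eqref{engulf}. The other properties hold by construction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stable}]
We use the notation and the norm of Lemma \ref{pants}. Let $P=\hV\setminus(D\cup D')$ and $\varphi=ji:M\times P\to X$. Put
$$E=Y\setminus i(M\times(\hV\setminus D)),\qquad E'=X\setminus j(Y_0).$$
Since $Y_0=E\sqcup i(M\times P)$, we have
$$X=\varphi(M\times P)\sqcup j(E)\sqcup E'.$$
By (3), the last two sets lie in $M\times B$, and so does $\varphi(M\times(P\cap B))$. We shall insert infinitely many copies of this decomposition into $X$ and shift the copies of $j(E)$.

Choose a hyperplane strictly separating $D$ from $D'$. Choose slightly larger open balls $D_+\supset D$ and $D'_+\supset D'$, concentric with $D$ and $D'$, whose closures lie in $B$ and miss the hyperplane. Let $t_n,t_n'$ $(n\ge1)$ be mutually orthogonal vectors parallel to the hyperplane, each of length $10\operatorname{diam}B$. Put $t_0=0$, and let $T_n$ be translation by $t_n$.

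There is a bilipschitz homeomorphism $\Lambda$ of $\hV$, equal to the identity near $\infty$, such that for all $n\ge1$,
\begin{equation}\label{hotel}
\Lambda=T_{n-1}T_n^{-1}\ \text{ on }D_++t_n,\qquad\Lambda=\id\ \text{ on }D_+'+t_n .
\end{equation}
Indeed, the sets $B+[t_n,t'_n]$ are uniformly separated. So there is a Lipschitz vector field that equals $t_n'-t_n$ on $D_++[t_n,t_n']$ for every $n$, and whose support is bounded and lies on the same side of the hyperplane as $D$. The same holds for the segments $[t_n',t_{n-1}]$ and the vectors $t_{n-1}-t_n'$. Let $\Lambda$ be the composition of the two time-one maps.

Let $P_\infty=\hV\setminus\bigcup_{n\ge1}((D\cup D')+t_n)$. Then $\Lambda(P_\infty)=P_\infty\setminus D$. Define $\varphi_\infty:M\times P_\infty\to X$ to be $T_n\varphi T_n^{-1}$ over $B+t_n$ for $n\ge1$, and the identity elsewhere. By (3) this is an embedding. Its image $U$ satisfies
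$$X=U\sqcup\bigsqcup_{n\ge1}T_nj(E)\sqcup\bigsqcup_{n\ge1}T_nE' .$$
Define
$$\Theta=\begin{cases}
i\,\varphi_\infty\Lambda\varphi_\infty^{-1}&\text{on }U,\\
j^{-1}T_1^{-1}&\text{on }T_1j(E),\\
i\,T_{n-1}T_n^{-1}&\text{on }T_nj(E),\ n\ge2,\\
i&\text{on }T_nE',\ n\ge1 .
\end{cases}$$
The map $\varphi_\infty\Lambda\varphi_\infty^{-1}$ takes $U$ onto $U\setminus(M\times D)$. So the first, third and fourth lines together map $X\setminus T_1j(E)$ bijectively onto $i(X\setminus(M\times D))=Y\setminus E$. The second line maps $T_1j(E)$ bijectively onto $E$. Thus $\Theta$ is a bijection.

It remains to see that each formula is valid on an open set. The set $U$ is open. By Lemma \ref{closed} and properties (1) and (2), so are
\begin{align*}
E_+&=E\cup i(M\times(D_+\setminus D))=Y\setminus i(M\times(\hV\setminus D_+)),\\
E_+'&=E'\cup\varphi(M\times(D'_+\setminus D'))=X\setminus j(Y\setminus i(M\times D_+')).
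\end{align*}
Let $z\in M\times(D_+\setminus D)$. By \eqref{hotel},
$$\Theta(T_n\varphi z)=i\,T_{n-1}\varphi z\quad(n\ge2),\qquad\Theta(T_1\varphi z)=iz=j^{-1}\varphi z .$$
So the second and third formulas hold on the open sets $T_nj(E_+)$. Likewise $\Theta(T_n\varphi z)=iT_n\varphi z$ for $z\in M\times(D'_+\setminus D')$, so the fourth formula holds on $T_nE'_+$.

The translations $T_n$ are uniformly bilipschitz on $\hV$. Hence $\Theta$ is a bijective embedding between length spaces, and so it is bilipschitz. Finally $\Theta(x,\infty)=i(x,\infty)$, and (4) applies.
\end{proof}

\section{Proof of the main results}\label{s5}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary \ref{approx} we may assume that $f$ and $g$ are Lipschitz. Identify $\hV$ with $S$. Propositions \ref{absorb} and \ref{stable} give bilipschitz homeomorphisms
$$\Omega_1\xleftarrow{\ \Xi_1\ }\Omega_1\times S\xrightarrow{\ \Theta\ }\Omega_2\times S\xrightarrow{\ \Xi_2\ }\Omega_2$$
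whose constants depend only on the data. Since $S$ is Lipschitz contractible and $\Xi_1$ is within distance $1/4$ of the projection, $\Xi_1^{-1}$ is uniformly homotopic to $x\mapsto(x,\infty)$. Also $\Xi_2$ is uniformly homotopic to the projection. Hence $\Xi_2\Theta\Xi_1^{-1}$ is uniformly homotopic to the $\Omega_2$-component of $\Theta(\cdot,\infty)$, which is $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}]
Necessity is Theorem \ref{vai}(1). Sufficiency follows from Theorem \ref{main} and Theorem \ref{vai}(2).
\end{proof}

For Theorem \ref{ext} we need two lemmas.

\begin{Le}\label{lul}
Let $\Omega$ be Lipschitz uniform. Then $d(p(x,t))\approx d(x)+t$, and $\Omega$ is uniform. If $\varphi_0,\varphi_1$ are Lipschitz maps from a domain to $\Omega$ such that $d\circ\varphi_0\approx d\circ\varphi_1$ and $|\varphi_0-\varphi_1|\lesssim d\circ\varphi_0$, then they are uniformly homotopic.
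\end{Le}

\begin{proof}
We have $|d(p(x,t))-d(x)|\le ct$ and $d(p(x,t))\ge t/c$, which gives the first claim. If $T\ge2c^2|x-y|$, then $|p(x,T)-p(y,T)|\le d(p(x,T))/2$. Join $x$ to $y$ by $p(x,[0,T])$, the segment $[p(x,T),p(y,T)]$, and $p(y,[0,T])$. For $T=2c^2|x-y|$ this is a uniform path. For the last claim use the same path with $x=\varphi_0(z)$, $y=\varphi_1(z)$ and $T=Cd(\varphi_0(z))$. Along it $d\approx d(\varphi_0(z))$, so \eqref{lu} shows that the resulting homotopy is Lipschitz for $k$.
\end{proof}

The next lemma is a form of the construction in \cite[Section 7]{BoS}.

\begin{Le}\label{scale}
Let $f:X_1\to X_2$ be a power quasisymmetric homeomorphism between nonempty subsets of $H$. There is $\sigma:X_1\times(0,\infty)\to(0,\infty)$ such that
\begin{enumerate}
\item[(1)] $u^\alpha\le\sigma(a,us)/\sigma(a,s)\le u^{1/\alpha}$ for $u\ge1$;
\item[(2)] $|fa-fb|\approx\sigma(a,|a-b|)$ for $a\ne b$;
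\item[(3)] $\sigma(a,s)\approx\sigma(a',s)$ if $|a-a'|\lesssim s$.
\end{enumerate}
If $\sigma'(fa,\cdot)$ is the inverse function of $\sigma(a,\cdot)$, then $\sigma'$ has the same properties with respect to $f^{-1}$.
\end{Le}

\begin{proof}
If $X_1$ is a point, take $\sigma(a,s)=s$. Otherwise let $\eta(t)=C\max(t^\alpha,t^{1/\alpha})$ be a distortion function for $f$. Put $m(u)=\min(u^\alpha,u^{1/\alpha})$ and
$$\sigma(a,s)=\sup_{b\ne a}|fa-fb|\,m(s/|a-b|).$$
Since $\eta(t)m(1/t)=C$, we get (2). Property (1) holds for each term of the supremum, and with (2) it shows that $\sigma$ is finite.

For (3) we may assume, by (1), that $0<|a-a'|\le s$. If $|a-b|\ge2|a-a'|$, then $|a-b|\approx|a'-b|$ and $|fa-fb|\approx|fa'-fb|$. So the terms of $\sigma(a,s)$ and $\sigma(a',s)$ given by $b$ are comparable. If $|a-b|<2|a-a'|$, the term of $\sigma(a,s)$ is at most
$$C|fa-fa'|\Big(\frac{|a-b|}{|a-a'|}\Big)^\alpha\Big(\frac{s}{|a-b|}\Big)^\alpha\le C\sigma(a',s).$$
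By symmetry, (3) follows.

Properties (1) and (2) pass directly to $\sigma'$. If $|fa-fa'|\lesssim r=\sigma(a,s)$, then $|a-a'|\lesssim s$. So $\sigma(a',s)\approx r$ and $\sigma'(fa',r)\approx s$, which is (3) for $\sigma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Let $f:\p\Omega_1\to\p\Omega_2$ be the given map, with $\sigma,\sigma'$ as in Lemma \ref{scale}. For $x\in\Omega_1$ choose $a_x\in\p\Omega_1$ with $|x-a_x|\le2d(x)$, and put $\sigma_x=\sigma(a_x,d(x))$. If $|x-y|\le d(x)/2$, then $\sigma_y\approx\sigma_x$ and $|fa_x-fa_y|\lesssim\sigma_x$. Apply Lemma \ref{smooth}, with $\rho=d/2$, to $x\mapsto fa_x$ and to $x\mapsto\log\sigma_x$. We obtain $\psi:\Omega_1\to H$ and $\lambda:\Omega_1\to(0,\infty)$ such that
$$|\psi(x)-fa_x|\lesssim\sigma_x,\qquad\lambda(x)\approx\sigma_x,$$
and near $x$ both are $C\sigma_x/d(x)$-Lipschitz in norm.

Let $p$ satisfy \eqref{lu} for $\Omega_2$. By Kirszbraun's theorem it extends to a Lipschitz map $H\times[0,\infty)\to H$. For $\xi\in\p\Omega_2$, continuity gives $|p(\xi,t)-\xi|\le ct$ and $B(p(\xi,t),t/c)\subset\Omega_2$. So for a large constant $K$, the point $\hat f(x)=p(\psi(x),K\lambda(x))$ lies in $\Omega_2$, and
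\begin{equation}\label{shadow}
d(\hat f x)\approx\sigma_x,\qquad|\hat fx-fa_x|\lesssim\sigma_x .
\end{equation}
In particular $\hat f$ is Lipschitz for $k$. Construct $\hat g:\Omega_2\to\Omega_1$ in the same way from $f^{-1}$ and $\sigma'$.

Let $y=\hat fx$, with associated boundary point $a_y\in\p\Omega_2$. Then $|a_y-fa_x|\lesssim\sigma_x$. Lemma \ref{scale} gives
$$\sigma'(a_y,d(y))\approx\sigma'(fa_x,\sigma_x)=d(x),\qquad|f^{-1}a_y-a_x|\lesssim d(x).$$
Hence $d(\hat g\hat fx)\approx d(x)$ and $|\hat g\hat fx-x|\lesssim d(x)$. By Lemma \ref{lul}, $\hat g\hat f$ is uniformly homotopic to the identity, and by symmetry so is $\hat f\hat g$. Theorem \ref{main} now gives a bilipschitz homeomorphism $F:(\Omega_1,k)\to(\Omega_2,k)$ at bounded distance from $\hat f$. By \eqref{qh}, $F$ also satisfies \eqref{shadow}.

For $a\in\p\Omega_1$ and $x\in\Omega_1$ we have $|x-a|\approx d(x)+|a_x-a|$. By \eqref{shadow} and the inequality $|Fx-fa|\ge d(Fx)$,
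$$|Fx-fa|\approx\sigma_x+|fa_x-fa|\approx\sigma(a,|x-a|).$$
So $Fx\to fa$ as $x\to a$, and $Fx\to\infty$ as $x\to\infty$. Both domains are uniform. By Theorem \ref{vai}, $F$ is quasisymmetric, and its quasisymmetric extension to the closures has boundary values $f$.

If $f$ is bilipschitz, we may take $\sigma(a,s)=s$. Then $d(Fx)\approx d(x)$, so $F$ is locally bilipschitz in norm with a uniform constant. Uniform domains are quasiconvex, so $F$ is bilipschitz.
\end{proof}

The last lemma shows that condition \eqref{lu} is a quasisymmetric invariant.

\begin{Le}\label{inv}
If $F:\Omega_1\to\Omega_2$ is a quasisymmetric homeomorphism and $\Omega_1$ is Lipschitz uniform, then so is $\Omega_2$.
\end{Le}

\begin{proof}
By Theorem \ref{vai}, $F$ extends to a power quasisymmetric map of the closures. Let $\sigma,\sigma'$ be given by Lemma \ref{scale} for this extension. Taking the infimum over boundary points in property (2), we get $d(Fz)\approx\sigma(z,d(z))$, and similarly for $F^{-1}$.

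On $A=\Omega_2\times[0,\infty)\subset H\oplus\R$ put $\rho(y,t)=d(y)+t$. Apply Lemma \ref{smooth} to $\log\sigma'(y,\rho)$ with the scale $\rho/4$. This gives a function $\lambda\approx\sigma'(y,\rho)$ whose logarithm is $C/\rho$-Lipschitz on balls of radius $\rho/C$. Let $p$ satisfy \eqref{lu} for $\Omega_1$, and set
$$x=F^{-1}y,\qquad z=p(x,t\lambda/\rho),\qquad q(y,t)=Fz .$$
Considering $t\le d(y)$ and $t\ge d(y)$ separately, we see that $d(x)+t\lambda/\rho\approx\lambda$. So $d(z)\approx\lambda$ and $|z-x|\lesssim t\lambda/\rho$. It follows that
$$d(q)\approx\rho,\qquad|q-y|\lesssim(t/\rho)^\alpha\rho .$$
If $(y,t)$ moves by at most $\delta\rho$, with $\delta$ small, then $z$ moves by at most $C\delta^\alpha\lambda$, and so $q$ moves by at most $C\delta^{\alpha^2}\rho$. Hence, for any fixed $\eps>0$, Lemma \ref{smooth} with $K=2$ gives a map $\tilde q$ with $|\tilde q-q|\le\eps\rho$ that is $C$-Lipschitz on balls of radius $\rho/C$.

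Choose $\eps$ and $\kappa$ so small that $|\tilde q-q|\le d(q)/2$ everywhere, and $|\tilde q-y|\le d(y)/2$ for $t\le2\kappa d(y)$. Put
$$\tilde p(y,t)=\tilde q+\chi\Big(\frac{t}{4\kappa d(y)}\Big)(y-\tilde q).$$
Then $\tilde p$ takes values in $\Omega_2$, and $d(\tilde p)\approx\rho$. Also $\tilde p=y$ for $t\le\kappa d(y)$, and therefore $|\tilde p-y|\lesssim t$ everywhere. The map $\tilde p$ is $C$-Lipschitz on balls of radius $\rho/C$. For pairs of points farther apart, the Lipschitz bound follows from $|\tilde p-y|\lesssim t$. So $\tilde p$ satisfies \eqref{lu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{riem}]
A half space is Lipschitz uniform, with $p(x,t)=x+te$ for the inner unit normal $e$. Its boundary is isometric to $H$. So the two conditions are necessary, by Lemma \ref{inv} and Theorem \ref{vai}. They are sufficient by Theorem \ref{ext}, because a quasisymmetric map of the connected space $H$ is power quasisymmetric.

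Inversions preserve cross ratios, and an inversion centered on the unit sphere takes the ball to a half space. This gives sufficiency in the second statement. Conversely, let $F$ map $\Omega$ onto the ball and be quasim\"obius, and let $\xi\in\p\Omega$. Compose $F$ with inversions centered at $\xi$ and at $F(\xi)$. By Theorem \ref{vai}(3), we get a quasisymmetric map of the inverted domain onto a half space, and the first statement applies.
\end{proof}

\section{Examples and open questions}\label{s6}

\begin{Ex}\label{model}
Let $X\subset H$ be closed and nonempty, and put $\Omega_X=(H\oplus H)\setminus(X\times\{0\})$. This domain has boundary $X\times\{0\}$. By \cite{N,BS} there is a Lipschitz retraction $r$ of $H$ onto $\{|v|\ge1\}$. Put
$$p((u,v),t)=(u,t\,r(v/t))\quad(t>0),\qquad p((u,v),0)=(u,v).$$
Since $r-\id$ is Lipschitz with bounded support, $p$ satisfies \eqref{lu}. By Theorem \ref{ext}, every Lipschitz uniform domain $\Omega$ is bilipschitz equivalent to the model $\Omega_{\p\Omega}$. In particular, the complement of a closed subspace of infinite dimension and infinite codimension is quasim\"obius equivalent to the ball, although it is dense.
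\end{Ex}

\begin{Ex}
The ball and $H\setminus\{0\}$ are both uniform and contractible. They are not quasim\"obius equivalent, by Theorem \ref{vai}(3). So ordinary homotopy equivalence is not enough in Theorem \ref{class}. The complement of a closed subspace of codimension two is uniform and its boundary is isometric to $H$, but it is not simply connected. So Lipschitz uniformity cannot be weakened to uniformity in Theorems \ref{ext} and \ref{riem}.
\end{Ex}

Section \ref{s3} depends on the transitivity of the orthogonal group, and Lemma \ref{smooth} depends on the inner product. This suggests the following.

\begin{question}
Is every Lipschitz homotopy equivalence between domains in $\ell_p$, $p\ne2$, with their quasihyperbolic metrics, homotopic to a bilipschitz homeomorphism?
\end{question}

Condition \eqref{lu} contracts all parts of the domain simultaneously. We do not know whether it is enough to contract one ball at a time.

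\begin{question}
Let $\Omega\subset H$ be an unbounded uniform domain. Suppose that for each $R$ there is $L$ such that every quasihyperbolic ball of radius $R$ can be contracted in $(\Omega,k)$ by an $L$-Lipschitz homotopy. Must $\Omega$ be Lipschitz uniform?
\end{question}

\end{document}
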